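\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\h}{\mathsf h}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dg}{\mathrm{diag}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Prym}{\mathrm{Prym}}

\begin{document}
\title[The Hitchin metric on the singular locus]{The asymptotics of the $\mathrm{SL}_2(\C)$-Hitchin metric on the singular locus: all strata and all directions}
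\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of the $\mathrm{SL}_2(\C)$-Hitchin metric near singular fibers of the Hitchin fibration, with no restriction on the orders of the zeros of the quadratic differential, on the point of the fiber, or on the tangent direction. Up to an exponentially small error, the three K\"ahler forms are the sum of a semi-flat term and one universal term for each zero. The latter is defined by solutions to the Hitchin equations on the plane with polynomial spectral curve. The estimate is uniform across the discriminant, and in odd degree it covers the complement of a compact set. Along a ray whose zeros have odd order, we deduce that the moduli space converges to a product of a flat space and wild Hitchin spaces of Argyres--Douglas type. We also prove, in every rank and coprime degree, that the curvature grows at most logarithmically. In rank two this rate is attained at the zeros of even order.
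\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed Riemann surface of genus $g\ge2$, and let $\M$ be the moduli space of trace-free rank two Higgs bundles with fixed determinant of degree $d$. Its stable locus carries Hitchin's hyperk\"ahler metric $g_{L^2}$ \cite{Hi87}. The Hitchin map $\HH:\M\to\mathcal B=H^0(K^2)$, $\Phi\mapsto\frac12\tr\Phi^2$, is proper, so the geometry of $\M$ at infinity is the geometry over large quadratic differentials.

Over differentials with simple zeros, Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} predicted that $g_{L^2}$ is exponentially close to the semi-flat metric. This is now a theorem, through the work of Mazzeo--Swoboda--Weiss--Witt \cite{MSWW16,MSWW19}, Dumas--Neitzke \cite{DN}, Fredrickson \cite{Fr} and Mochizuki \cite{Mo23}. The semi-flat metric is singular along the discriminant, and these results leave out a conical neighborhood of it.

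Much less is known in that neighborhood. Mochizuki--Szab\'o \cite{MS} proved exponential convergence of solutions for Higgs bundles pushed forward from the normalized spectral curve. He, Horn and Li \cite{HHL} extended this to locally fiducial Higgs bundles. They also showed that the restriction of $g_{L^2}$ to the closed strata of the singular fibers is exponentially close to a semi-flat metric, answering a question of Hitchin \cite{Hi21}. These strata have positive codimension, and the result concerns only the directions tangent to them. The general problem is the following.

\begin{question}\label{q:main}
What is the asymptotic form of $g_{L^2}$ near a singular Hitchin fiber, at all of its points and in all directions?
\end{question}

At a double zero the expected answer involves the Ooguri--Vafa metric \cite{GMN1,FZ}. Tulli \cite{Tu} and Nackan \cite{Na} described that metric by framed harmonic bundles on the plane, and Huang--Wang--Xu \cite{HWX} found the corresponding singularity of the special K\"ahler metric. At zeros of higher order, Fredrickson--Neitzke \cite[Section 1]{FN} proposed the harmonic bundles of the Argyres--Douglas theories as local models. In this paper we answer Question \ref{q:main} for zeros of every order.

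\subsection{The metric near a singular fiber}
We encode the hyperk\"ahler structure in the twistor form $\varpi=\varpi(\zeta)$, $|\zeta|=1$. This is a Laurent polynomial in $\zeta$ whose coefficients are fixed multiples of $\omega_J+i\omega_K$, $\omega_I$ and $\omega_J-i\omega_K$. They determine $g_{L^2}$ algebraically.

For $m\ge1$, let $\W_m$ be the space of solutions to the Hitchin equations on $\C$, framed at infinity, with
\[
\tfrac12\tr\Phi^2=(z^m+c_{m-2}z^{m-2}+\dots+c_0)\,dz^2,\qquad c_j\in\C\ \text{arbitrary}.
\]
It carries a regularized Atiyah--Bott form $\varpi_m$. The pair $(\W_m,\varpi_m)$ depends only on $m$.

Let $q_0\neq0$ have zeros $p\in Z$ of orders $m_p$, and let $B$ be a small neighborhood of $q_0$ in $\mathcal B$. A \emph{gluing datum} consists of $q\in B$, a decoupled solution with differential $t^2q$ outside fixed disks around $Z$, and a matching point of $\W_{m_p}$ for each $p$. Let $\Y_t$ be the space of gluing data. The decoupled solution defines a semi-flat form $\varpi^{\ab}$, which is a constant-coefficient form in its periods $\zeta^{-1}Z_\gamma+i\vartheta_\gamma+\zeta\bar Z_\gamma$. Precise definitions are in Section \ref{sec:models}.

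\begin{theorem}\label{thm:main}
Let $0\ne q_0\in\mathcal B$. If $d$ is even, assume that $q_0$ is not the square of a holomorphic $1$-form. There are a neighborhood $B$ of $q_0$ and $t_0>0$ such that the following holds for $t\ge t_0$.
\begin{enumerate}
\item[(i)] Gluing defines a diffeomorphism $\Psi_t:\Y_t\to\HH^{-1}(t^2B)$ over $B$. The solution representing $\Psi_t(y)$ is exponentially close to the glued pair on all of $\Sigma$.
\item[(ii)] For each $k\geq 0$ there are $C_k,\varepsilon_k>0$, independent of $t$, such that everywhere on $\HH^{-1}(t^2B)$
\[
\Big|\nabla^k\Big(\varpi-\varpi^{\ab}-\sum_{p\in Z}\varpi_{m_p}\Big)\Big|_{g_{L^2}}\le C_ke^{-\varepsilon_kt}.
\]
Here $\nabla$ is the Levi-Civita connection of $g_{L^2}$.
\end{enumerate}
\end{theorem}

The set $B$ is open and independent of $t$, so the estimate holds however the zeros of $q$ collide. If $d$ is odd, finitely many such sets cover the unit sphere of $\mathcal B$, and the theorem describes $g_{L^2}$ on the complement of a compact subset of $\M$. If the local solutions are held fixed, only $\varpi^{\ab}$ survives. This is the semi-flat behavior found in \cite{HHL}.

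\subsection{Limits along rays and the growth of curvature}
For $m=2k+1$, let $\M_m\subset\W_m$ be the locus where $c_j=0$ for all $j\ge k$. On it $\varpi_m$ needs no regularization. Its points are the harmonic bundles of the Argyres--Douglas theory of type $(A_1,A_{m-1})$; compare \cite{BB,FN}. The space $\M_1$ is a point. Write $\widetilde S$ for the normalized spectral curve of $q_0$.

\begin{theorem}\label{thm:odd}
For odd $m$, the form $\varpi_m$ makes $\M_m$ a hyperk\"ahler manifold. Suppose all zeros of $q_0$ have odd order, and let $g_\infty$ be the product metric on
\[
\M_\infty=H^0(\widetilde S,K_{\widetilde S})^-\times\Prym(\widetilde S/\Sigma)\times\prod_{p\in Z}\M_{m_p},
\]
flat on the first two factors. Let $U\subset\M_\infty$ be a relatively compact neighborhood of the central fiber, where the first coordinate and all $c_j$ vanish. For large $t$ there are open embeddings $\Theta_t:U\to\M$ which map the central fiber onto $\HH^{-1}(t^2q_0)$ and satisfy, for every $l$,
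\[
\|\Theta_t^*g_{L^2}-g_\infty\|_{C^l(U)}=O(t^{-\delta}),\qquad \delta=1/(2+\max_p m_p).
\]
\end{theorem}

At zeros of even order the curvature is instead unbounded, and we determine its growth.

\begin{theorem}\label{thm:curv}
\begin{enumerate}
\item[(i)] In every rank $n$ and degree $d$ with $\gcd(n,d)=1$, the Hitchin metric satisfies $|\Rm|\le C\log(2+\|\Phi\|_{L^2})$ on the whole moduli space. The same bound holds on the regions of Theorem \ref{thm:main}.
\item[(ii)] Let $n=2$, and suppose $q_0$ is not a square. If all zeros of $q_0$ have odd order, then $|\Rm|$ stays bounded on $\HH^{-1}(t^2q_0)$ as $t\to\infty$. Otherwise $|\Rm|\ge c\log t$ at some point within distance $C(\log t)^{-1/2}$ of this fiber.
\end{enumerate}
\end{theorem}

The proofs use Mochizuki's decoupling estimates \cite{Mo16} and the normal form of Hubbard--Masur \cite{HM}. The gluing scheme descends from \cite{MSWW16}, and the use of Stokes' theorem to remove polynomial terms from \cite{DN,Mo23}. Wild local models appear at punctures in \cite{CL,Ca}. The new ingredient is a single elliptic system whose diagonal part lives on $\Sigma$ and whose off-diagonal part lives on copies of the plane. It produces exponentially accurate local models for every Higgs bundle, locally fiducial or not.

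Theorem \ref{thm:main} does not treat squares in even degree, over which $\M$ has singular points. We do not claim that the sum $\varpi^{\ab}+\sum\varpi_{m_p}$ is itself exactly hyperk\"ahler.

\section{Higgs bundles and the Hitchin equations}\label{sec:prelim}
This section fixes notation and collects the estimates that hold uniformly on the moduli space. The rank is two, except in Lemma \ref{lem:gap} and Section \ref{ssec:upper}.

\subsection{The twistor form}
Fix a Hermitian bundle $E$ of degree $d$ and a unitary connection on $\det E$. A \emph{Higgs pair} $x=(A,\Phi)$ is a unitary connection inducing the given one, together with a trace-free $(1,0)$-form $\Phi$ such that $\bar\partial_A\Phi=0$. Put
\[
q(x)=\tfrac12\tr\Phi^2,\qquad \mu(x)=i*(F_A^\perp+[\Phi,\Phi^*]),
\]
where $\perp$ denotes the trace-free part. We call $x$ a \emph{solution} if $\mu(x)=0$. Complex gauge transformations of determinant one act by conjugating $(\bar\partial_A,\Phi)$. For Hermitian trace-free $\gamma$,
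\[
\frac{d}{ds}\Big|_{s=0}\mu(e^{s\gamma}\cdot x)=L_x\gamma,\qquad L_x=D_x^*D_x,\qquad D_x\gamma=(d_A\gamma,[\Phi+\Phi^*,\gamma]).
\]
Every stable orbit contains a solution, unique up to unitary gauge \cite{Hi87}. The $g_{L^2}$-norm of a tangent vector is the least $L^2$-norm of a representative of its Dolbeault class.

For a solution, $\nabla_x=d_A+\zeta^{-1}\Phi+\zeta\Phi^*$ is flat on $\mathfrak{sl}(E)$. On a family of solutions $x_s$, the twistor form is
\begin{equation}\label{eq:twistor}
\varpi(v,v')=\int_\Sigma\tr(\partial_v\nabla_x\wedge\partial_{v'}\nabla_x).
\end{equation}
By Stokes' theorem it does not change if a $\nabla_x$-exact form is added to $\partial_v\nabla_x$. In particular, it is invariant under $s$-dependent gauge transformations and isotopies of $\Sigma$.

\subsection{Conventions on estimates}
A quantity is \emph{moderate} if it is $O(t^N)$ for some $N$. It is \emph{negligible} if it is $O(e^{-ct})$ for some $c>0$. For a section, we require this of each covariant derivative. For a family over a ball of radius $t^{-N}$, we also require it of each derivative in the parameter. Constants may depend on the number of derivatives, but not on the point of the moduli space. A pair is moderate if $F_A$ and $\Phi$ are. We use three standard facts, shrinking $B$ and parameter balls when necessary.
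\begin{enumerate}
\item[(E1)] The local Schauder estimates for our operators hold with moderate constants when the coefficients are moderate. This follows by rescaling balls of radius $t^{-N}$.
\item[(E2)] A moderate section or family with negligible supremum is negligible. This follows by interpolation.
\item[(E3)] Let $\F(s,U)$ be a map of Banach spaces with moderate derivatives on balls of radius $t^{-N}$, and let $\partial_U\F(s,0)$ have a moderate inverse. If the family $\F(s,0)$ is negligible, then for large $t$ there is exactly one zero $U(s)$ in a ball of radius $t^{-N'}$, and it is a negligible family. If instead $\F(0,0)=0$, there is a moderate family of zeros over a ball of radius $t^{-N'}$. This is the contraction principle.
\end{enumerate}

\subsection{The equations away from the zeros}
Suppose $q=q(x)$ has no zeros on an open set. A Higgs pair there is \emph{abelian} if the eigenlines of $\Phi$ are orthogonal. It then has the form $(a,\lambda\h)$. Here $\lambda^2=q$, the Hermitian involution $\h$ has the given eigenlines, and $a$ is any unitary connection preserving them. The objects $\lambda$ and $\h$ are defined up to a common sign. An abelian pair is a solution exactly when $F_a^\perp=0$, and we then call it \emph{decoupled}.

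Every Higgs pair can be written uniquely as
\begin{equation}\label{eq:fermi}
x=e^\beta\cdot(a,\lambda\h),\qquad\beta\ \text{Hermitian and off-diagonal with respect to }\h.
\end{equation}
Indeed, at each point the metrics that make the eigenlines orthogonal form a geodesic in hyperbolic $3$-space, and \eqref{eq:fermi} is its normal exponential map.

\begin{lemma}\label{lem:eq}
For small $|\beta|$ we have
\[
\mu(x)=\Gamma(\beta)\big(i*F_a^\perp+M_a\beta-Q(a,\beta)\big),\qquad M_a=d_a^*d_a+16|q|.
\]
Here $\Gamma(\beta)$ is an invertible linear map, smooth in $\beta$, with $\Gamma(0)=1$. Moreover $Q=Q_1(\beta,d_a\beta)+|q|Q_2(\beta)$, where $Q_1,Q_2$ are smooth, gauge equivariant, and vanish to second order at the origin.
\end{lemma}
\begin{proof}
Expanding $\mu(x)$ gives an expression that is affine in $(F_a^\perp,d_a^*d_a\beta)$. Its linear coefficient $\Gamma(\beta)$ depends only on $\beta$ and is the identity at $\beta=0$. The remaining terms are quadratic in $d_a\beta$, or are $|q|$ times a function of $\beta$ with linear part $16\beta$.
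\end{proof}

\begin{lemma}[{\cite[Section 2]{Si}, \cite[Section 2]{Mo16}}]\label{lem:decay}
Let $x$ be a solution on the unit disk and let $\tau\ge1$. The following hold on $|z|\le\frac12$ with universal constants.
\begin{enumerate}
\item[(a)] If $|q(x)|\le\tau^2$, then $|\nabla_A^k\Phi|\le C_k\tau^{k+1}$.
\item[(b)] If $q(x)=\tau^2dz^2$, then $|\nabla_a^k\beta|+|\nabla_a^kF_a^\perp|\le C_ke^{-c\tau}$.
\end{enumerate}
\end{lemma}
The cited results bound $\Phi$ and the failure of the eigenlines to be orthogonal. The remaining bounds follow from the equations by elliptic regularity on balls of radius $1/\tau$.

\subsection{The spectral gap}
We use a logarithmic inequality in the spirit of \cite{BG}. If $\|\phi\|_{L^1}\le C$ and $|\phi|\le Ct^4$ on $\Sigma$, and $\bar f$ is the mean of $f$, then
\begin{equation}\label{eq:log}
\Big|\int_\Sigma\phi\,(f-\bar f)\Big|\le C\sqrt{\log t}\,\|df\|_{L^2}.
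\end{equation}
Indeed, the Green operator $G$ has a logarithmic kernel, so $\langle G\phi,\phi\rangle\le C\log t$.

\begin{lemma}\label{lem:gap}
Let $x$ be a Higgs pair of rank $n$ on $\Sigma$ with $|\Phi|\le C_0t$ and $|\mu(x)|\le1/t$. Assume that $\gcd(n,d)=1$, or that $n=2$ and $t^{-2}q(x)$ lies in a fixed compact set containing no square. For large $t$, every Hermitian trace-free $\gamma$ satisfies
\[
\|\gamma\|_{L^2}^2\le C\log t\,\|D_x\gamma\|_{L^2}^2.
\]
\end{lemma}
\begin{proof}
Otherwise there is a sequence with $t\to\infty$, $L_x\gamma=\epsilon\gamma$, $\|\gamma\|_{L^2}=1$ and $\epsilon\log t\to0$. Kato's inequality gives $d^*d|\gamma|\le\epsilon|\gamma|$, hence $|\gamma|\le C$. Rescale a ball of radius $1/t$ to unit size. The curvature and the Higgs field become bounded, so $D_x\gamma$ is bounded in $C^{1/2}$ in a Coulomb gauge. Its $L^2$-norm is scale invariant and tends to zero. Thus $\sup|D_x\gamma|=o(t)$.

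The ordered eigenvalues $e_j$ of $\gamma$ satisfy $|de_j|\le|D_x\gamma|$. Apply \eqref{eq:log} to averages over balls of radius $t^{-2}$. This shows that the oscillation of $e_j$ is at most $C\sqrt{\epsilon\log t}+o(1/t)$, which tends to zero. Since $\gamma$ is trace-free of norm one, two consecutive eigenvalues are uniformly separated. We obtain a smooth spectral projection $\Pi$ of rank $0<r<n$ with $|D_x\Pi|\le C|D_x\gamma|$.

We have $\tr(\Pi[\Phi,\Phi^*])=O(|[\Phi,\Pi]|^2)$. The Chern--Weil formula therefore gives
\[
|\deg(\Pi E)-rd/n|\le C(\epsilon+1/t),
\]
which is impossible if $\gcd(n,d)=1$. In the second case, pass to a subsequence with $t^{-2}q(x)\to q_\infty$. We have $(\tr\Pi\Phi)^2-q(x)=O(|[\Phi,\Pi]|^2)=o(t^2)$. So $t^{-1}\tr\Pi\Phi$ selects a continuous branch of $\sqrt{q_\infty}$ outside small disks around the zeros. This branch extends over the disks, and $q_\infty$ is a square, a contradiction.
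\end{proof}

From now on $q_0$ is as in Theorem \ref{thm:main}. Then Lemma \ref{lem:gap} applies over $t^2B$ for small $B$.

\begin{corollary}\label{cor:charts}
\begin{enumerate}
\item[(a)] Let $x$ be a moderate Higgs pair with $|\Phi|\le Ct$, $q(x)\in t^2B$ and $\mu(x)$ negligible. Then $x$ is stable, and $e^\gamma\cdot x$ is a solution for a negligible Hermitian $\gamma$. The same holds for families.
\item[(b)] Each point of $\HH^{-1}(t^2B)$ is the center of a chart of radius $t^{-N}$ represented by a moderate family of solutions. In this chart $g_{L^2}$ is moderate and within a factor two of the Euclidean metric. A moderate family of solutions is a moderate map in these charts.
\end{enumerate}
\end{corollary}
\begin{proof}
By (E1) and Lemma \ref{lem:gap}, $L_x^{-1}$ is moderate on H\"older spaces. For (a), apply (E3) to $\gamma\mapsto\mu(e^\gamma\cdot x)$. The resulting solution is irreducible by Lemma \ref{lem:gap}.

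For (b), solutions are moderate by Lemma \ref{lem:decay}(a). The linearized Hitchin equations and the Coulomb condition form an operator $\mathcal D$ for which $\mathcal D\mathcal D^*$ consists of four copies of $L_x$. Apply (E3) to solve for $x+s+\mathcal D^*\psi(s)$ with $s\in\ker\mathcal D$. The metric is the $L^2$-norm after projecting by $1-D_xL_x^{-1}D_x^*$, so it is moderate. Finally, (E3) puts any moderate family in Coulomb gauge relative to its center.
\end{proof}

\section{The local models and the gluing data}\label{sec:models}
In this section we define the spaces and forms that appear in Theorem \ref{thm:main}.

\subsection{Solutions on the plane}
Let $\mathcal P_m$ be the space of monic polynomials of degree $m$ with no term $z^{m-1}$. Let $y$ be any $\mathrm{SU}(2)$ solution on $\C$ with $q(y)=P\,dz^2$ and $P\in\mathcal P_m$. Write $z=re^{i\theta}$ and $\lambda=\sqrt P\,dz$. For $r$ larger than the moduli of the roots, write $y=e^\beta\cdot(a,\lambda\h)$. By Lemma \ref{lem:decay}(b), $\beta$ and $F_a$ are $O(\exp(-cr^{1+m/2}))$, as are their covariant derivatives.

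Use the metric $|z|^m|dz|^2$. For a decaying diagonal section $f$, put
\[
\mathcal If=i\Big(\int_r^\infty f(\varrho e^{i\theta})\,\varrho^{m+1}d\varrho\Big)d\theta,\qquad\text{so that}\quad i*d\,\mathcal If=f.
\]
Set $b=\mathcal I(i*F_a)$. Then $a-b$ is flat, and $y^\infty=(a-b,\lambda\h)$ is a decoupled solution canonically attached to $y$.

Let $E_\infty$ be the flat bundle on $\C^*$ that is trivial for even $m$ and has holonomy $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ for odd $m$. Take $\h=\dg(1,-1)$ on it, so that $\lambda\h$ is single valued. Every decoupled solution on an annulus surrounding the roots is isomorphic to
\begin{equation}\label{eq:standard}
(d+i\alpha\h\,d\theta,\ \lambda\h),\qquad\alpha\in\mathbb R,\qquad\alpha=0\ \text{ if $m$ is odd}.
\end{equation}
A \emph{frame} is such an isomorphism. For even $m$ we identify frames that differ by $e^{ik\theta\h}$, $k\in\mathbb Z$. The frames then form a circle, and $\alpha$ is defined modulo $\mathbb Z$. For odd $m$ the frame is unique up to sign.

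\begin{definition}
$\W_m$ is the set of isomorphism classes of solutions $y$ as above, together with a frame of $y^\infty$. A family is \emph{smooth} if, locally in the parameter $s$, it has a gauge with the following properties. It is jointly smooth in $(s,z)$. The frames are the identity for large $r$. All derivatives of $\beta$ and $b$ decay faster than every power of $r$.
\end{definition}

Let $\nu$ be the coefficient of $z^{-1}$ in the expansion of $\sqrt P$ at infinity; it is zero for odd $m$. Let $W$ be $\nu\log r$ plus the termwise primitive of the other terms. Then $\lambda=dW+i\nu\,d\theta$, and the flat connection of \eqref{eq:standard} is
\[
d+d(\zeta^{-1}W+\zeta\bar W)\h+\mathfrak m\,\h\,d\theta,\qquad\mathfrak m=i(\zeta^{-1}\nu+\alpha-\zeta\bar\nu).
\]
For a smooth family and a tangent vector $v$ to its parameter space, put
\begin{equation}\label{eq:sigma}
\sigma_v=\partial_v(\zeta^{-1}W+\zeta\bar W)\,\h
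\end{equation}
for large $r$, and extend $\sigma_v$ smoothly over $\C$. Define
\[
\eta_v=\partial_v\nabla_y-\nabla_y\sigma_v,\qquad\varpi_m(v,v')=\int_\C\tr(\eta_v\wedge\eta_{v'}).
\]
The form $\eta_v$ equals $\partial_v\mathfrak m\,\h\,d\theta$ up to a rapidly decaying term, so the integral converges. By Stokes' theorem it is independent of the extension and of the gauge. Thus $\varpi_m$ is a $2$-form on every smooth family in $\W_m$. For $m=2$, a regularization of this kind appears in \cite{Na}.

\subsection{The normal form at the zeros}
By \cite[Proposition 3.1]{HM}, for $q$ near $q_0$ there are coordinates $z=z_{p,q}$ near each $p\in Z$, depending holomorphically on $q$, in which
\[
q=P_p(q)\,dz^2,\qquad P_p(q)\in\mathcal P_{m_p},\qquad P_p(q_0)=z^{m_p}.
\]
The variations of $q$ and $P=P_p(q)$ are related by
\begin{equation}\label{eq:HM}
\dot q=(\dot P+P'\xi+2P\xi')\,dz^2,
\end{equation}
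where the holomorphic function $\xi$ is the variation of the coordinate.

Multiplying $q_0$ by a positive constant only reparametrizes $t$. So we may assume that the coordinates are defined on disjoint disks $\Delta_p(9)=\{|z|<9\}$, and that the roots of $P_p(q)$ lie in $\Delta_p(\frac12)$ for $q\in B$. Put $\Sigma_r=\Sigma\setminus\bigcup_p\overline{\Delta_p(r)}$. We choose the connection on $\det E$ to be flat near the disks.

Choose diffeomorphisms $f_q$ of $\Sigma$, smooth in $q$ and supported near the disks, with $f_{q_0}=\mathrm{id}$ and $z_{p,q}\circ f_q=z_{p,q_0}$ on $\Delta_p(8)$. We pull everything back by $f_q$. The disks and their coordinates are then fixed, while the complex structure elsewhere varies smoothly with $q$. This does not affect \eqref{eq:twistor}. We use conformal metrics on $\Sigma$ that equal $|z|^{m_p}|dz|^2$ on $2\le|z|\le8$.

In the coordinate $\tilde z=t^{2/(m+2)}z$, with $m=m_p$, the differential $t^2q$ is given by a polynomial $\widetilde P_p(t,q)\in\mathcal P_m$. Its coefficients are
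\begin{equation}\label{eq:scale}
\tilde c_j=t^{2(m-j)/(m+2)}c_j(q).
\end{equation}
The coordinate $\tilde z$ is used to identify local solutions with points of $\W_m$ and to define $W$. All estimates are made in the coordinate $z$.

\subsection{Gluing data}
\begin{definition}
A \emph{gluing datum} $y$ consists of:
\begin{enumerate}
\item a point $q\in B$;
\item a decoupled solution $y_0=(a_0,\Phi_0)$ on $E|_{\Sigma_3}$ with differential $t^2q$;
\item for each $p\in Z$, a solution $y_p$ on $\C$ with differential $t^2P_p(q)\,dz^2$;
\item for each $p\in Z$, an isomorphism $\iota_p$ of $y_p^\infty$ with $y_0$ over $3<|z|<6$.
\end{enumerate}
The set of isomorphism classes of gluing data is $\Y_t$.
\end{definition}

A frame of $y_0$ at $p$ induces a frame of $y_p^\infty$, and hence a point of $\W_{m_p}$. A family of gluing data is smooth if $q$, the framed $y_0$ and the framed $y_p$ are smooth for a local choice of frames. When we call a bijection between $\Y_t$ and a manifold a diffeomorphism, we mean that it identifies smooth families with smooth maps.

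For such a family, choose a gauge in which the eigenlines of $y_0$ and the frames are independent of $s$. Extend \eqref{eq:sigma} from the annuli to a diagonal section on $\Sigma_3$, and put
\[
\eta_v^0=\partial_v\nabla_{y_0}-d\sigma_v,\qquad\varpi^{\ab}(v,v')=\int_{\Sigma_3}\tr(\eta^0_v\wedge\eta^0_{v'}).
\]
The integrand vanishes on the annuli, where $\eta_v^0=\partial_v\mathfrak m\,\h\,d\theta$.

Write $\eta_v^0=\hat\eta_v\h$. Then $\hat\eta_v$ is a closed odd form on the spectral double cover of $\Sigma_3$, and $\varpi^{\ab}(v,v')=\int\hat\eta_v\wedge\hat\eta_{v'}$ over that cover. By Stokes' theorem this depends only on the periods of $\hat\eta_v$ and $\hat\eta_{v'}$ along cycles, and along arcs $\gamma$ that end on the boundary at $\theta=0$. These periods are the derivatives of
\[
\zeta^{-1}Z_\gamma+i\vartheta_\gamma+\zeta\bar Z_\gamma,\qquad Z_\gamma=\int_\gamma t\sqrt q-W|_{\partial\gamma},
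\]
where $e^{-i\vartheta_\gamma}$ is the framed holonomy of the eigenline, relative to a fixed reference connection. This is the description of $\varpi^{\ab}$ in the introduction.

Rotating the frame at $p$ by $e^{ic(s)\h}$ adds a constant multiple of $\h$ to $\sigma_v$. This changes $\varpi^{\ab}$ and $\varpi_{m_p}$ by the same integral over a circle, with opposite orientations. Hence $\varpi^{\ab}+\sum_p\varpi_{m_p}$ is independent of the frames.

\section{Exponential approximation of solutions}
In this section we prove Theorem \ref{thm:main}(i).

\subsection{The gluing map}
Let $\chi$ be a cut-off function equal to $1$ on the disks $\Delta_p(4)$ and to $0$ on $\Sigma_5$. Given a gluing datum $y$, let $\beta_p$ and $b_p$ be the fields attached to $y_p$. Use the $\iota_p$ to glue the bundles, and set
\[
G(y)=y_p\ \text{ on }\Delta_p(4),\qquad G(y)=e^{\chi\beta_p}\cdot(a_0+\chi b_p,\Phi_0)\ \text{ on }\Sigma_3.
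\]
The two formulas agree on the overlap. The glued bundle has determinant $\det E$, so it is isomorphic to $E$. Thus $G(y)$ is a Higgs pair with differential $t^2q$.

By Lemmas \ref{lem:eq} and \ref{lem:decay}, $G(y)$ is moderate, its Higgs field is $O(t)$, and $\mu(G(y))$ is negligible. By Corollary \ref{cor:charts}(a), it is stable and negligibly close to a solution. We define
\[
\Psi_t(y)=[G(y)]\in\HH^{-1}(t^2B).
\]
This map takes smooth families to smooth maps. It remains to invert it.

\subsection{The inverse}
On $T_p=\{|z|\geq2\}\subset\C$ we use the metric $|z|^m|dz|^2$, with $m=m_p$. It has bounded geometry, and in it $|t^2P_p\,dz^2|$ is comparable to $t^2$. Put $\ell=3(m+2)$. Let $C^{k,1/2}_\ell$ be the space of sections $\beta$ for which $|z|^\ell\beta$ is bounded in $C^{k,1/2}$. The operator
\begin{equation}\label{eq:I}
\mathcal I:C^{1,1/2}_{2\ell}\to C^{1,1/2}_\ell
\end{equation}
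is bounded. Indeed, the integration costs a factor $r^{m+2}$, and the $3/2$ angular derivatives cost $r^{3(m+2)/4}$.

\begin{proposition}\label{prop:inverse}
Let $x_s$ be the family of solutions of a chart in Corollary \ref{cor:charts}(b). For each $s$ there is exactly one $y_s\in\Y_t$ with $\Psi_t(y_s)=[x_s]$, and these form a smooth family. After a moderate family of gauge transformations of $x_s$, the following are negligible together with all their $s$-derivatives:
\begin{enumerate}
\item $y_p-x$ on $\Delta_p(4)$ and $y_0-x$ on $\Sigma_3$, in $C^{1,1/2}$;
\item $\beta_p$ in $C^{2,1/2}_\ell$ and $b_p$ in $C^{1,1/2}_\ell$, on $|z|\ge3$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the reference pair.} Decompose $x$ on $\Sigma_1$ as in \eqref{eq:fermi}. The off-diagonal field is a negligible family, by Lemma \ref{lem:decay}(b) and (E2). Cut it off between $|z|=1$ and $|z|=2$. This gives a family $\bar x$ of Higgs pairs that is complex gauge equivalent and negligibly close to $x$. On $\Sigma_2$ it is an abelian pair $(\bar a,\bar\Phi)$. Applying a moderate family of unitary gauge transformations, we make its eigenlines on $\Sigma_2$ independent of $s$.

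Let $\rho(re^{i\theta})=\rho(r)e^{i\theta}$, where $\rho(r)$ is smooth and nondecreasing, equal to $r$ for $r\le6$ and to $7$ for $r\ge8$. On $T_p$ we take the bundle $\rho^*E$ with the pulled-back eigenlines. We extend $\bar\Phi$ to it with eigenvalues $\pm t\sqrt{P_p}\,dz$. Norms on $T_p$ are defined by the connection $\rho^*\bar a$ at $s=0$.

\emph{Step 2: the equations.} Let $\mathcal V^k$ be the space of triples $U=(\gamma,u,\beta)$ of Hermitian trace-free sections of class $C^{k,1/2}$, where
\begin{itemize}
\item $\gamma$ is defined on the disks $\Delta_p(4)$;
\item $u$ is diagonal and defined on $\Sigma_2$;
\item $\beta$ is off-diagonal and lies in $C^{k,1/2}_\ell(T_p)$ for each $p$;
\item $\gamma=u+\beta$ on the annuli $2<|z|<4$.
\end{itemize}
The unknowns are $U\in\mathcal V^2$ and a skew-Hermitian diagonal $1$-form $b\in C^{1,1/2}_\ell$ on each $\{|z|\ge3\}$.

Let $\hat\gamma$ be the section on $\Sigma$ equal to $\gamma$ on the disks and to $u+\chi\beta$ on $\Sigma_2$. Fix a cut-off function $\kappa$ supported in $\Sigma_2$ and equal to $1$ on $\Sigma_3$. Put
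\[
x'=e^{\hat\gamma-\kappa u}\cdot e^{\kappa u}\cdot\bar x,\qquad
a^u=\bar a+\partial u-\bar\partial u,\qquad a_0=a^u-\chi b,\qquad a_p=\rho^*a_0+b.
\]
On $\Sigma_3$ we have $x'=e^{\chi\beta}\cdot(a^u,\bar\Phi)$, and on $3<|z|<4$ we have $a_p=a^u$. Write $Q(a_p,\beta)=Q^{\dg}+Q^{\off}$, and consider
\begin{align*}
\F_1&=\Gamma(\kappa\beta)^{-1}\mu(x')&&\text{on }\Delta_p(4),\\
\F_2&=i*F^\perp_{a^u}-\chi Q^{\dg}-i*(d\chi\wedge b)&&\text{on }\Sigma_3,\\
\F_3&=M_{a_p}\beta-Q^{\off}&&\text{on }\{|z|\ge3\}\subset\C,\\
\F_4&=b-\mathcal IQ^{\dg}&&\text{on }\{|z|\ge3\}\subset\C.
\end{align*}
By Lemma \ref{lem:eq}, $\F_1=\F_2+\F_3$ on $3<|z|<4$. So the first three components define an element of $\mathcal V^0$. Since $Q$ vanishes to second order, $Q^{\dg}\in C^{1,1/2}_{2\ell}$, and \eqref{eq:I} applies. We obtain a smooth map
\[
\F:\mathcal V^2\oplus C^{1,1/2}_\ell\longrightarrow\mathcal V^0\oplus C^{1,1/2}_\ell,
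\]
defined near the origin, with moderate derivatives in $(s,U,b)$. Its value at the origin is given by $\mu(\bar x)$, which is a negligible family.

\emph{Step 3: the linear estimate.} Up to an operator of negligible norm, the derivative of $\F$ at the origin is
\[
(U,b)\mapsto\big(\mathcal LU-(0,i*(d\chi\wedge b),0),\ b\big),\qquad
\mathcal LU=(L_{\bar x}\gamma,\ d^*du,\ M_{\rho^*\bar a}\beta).
\]
This is triangular, so it suffices to show that $\mathcal L:\mathcal V^2\to\mathcal V^0$ has a moderate inverse. On $\Sigma_2$ the operator $L_{\bar x}$ is the direct sum of $d^*d$ and $M_{\bar a}$. Hence $\mathcal L$ is the self-adjoint operator of the quadratic form
\[
\mathcal Q(U)=\sum_p\int_{\Delta_p(3)}|D_{\bar x}\gamma|^2+\int_{\Sigma_3}|du|^2+\sum_p\int_{|z|>3}\big(|d_{\rho^*\bar a}\beta|^2+16|t^2P_p\,dz^2|\,|\beta|^2\big).
\]
The last term controls the $L^2$-norm of $\beta$ on $|z|>3$. Consequently $\|D_{\bar x}\hat\gamma\|^2_{L^2}\le C\mathcal Q(U)$. Lemma \ref{lem:gap} for $\bar x$ now gives
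\[
\|U\|_{L^2}^2\le C\log t\;\mathcal Q(U).
\]
Elements of $\mathcal V^0$ are square integrable. So for $V\in\mathcal V^0$ of norm one, $\mathcal LU=V$ has a unique weak solution, and its $L^2$-norm is moderate.

By (E1), $U$ is moderate in $C^{2,1/2}$ on $\Sigma$ and on $|z|\le9$, and $\beta\to0$ at infinity. On $|z|\ge8$, Kato's inequality gives $(d^*d+ct^2)|\beta|\le C|z|^{-\ell}$. For large $t$ we also have $(d^*d+ct^2)|z|^{-\ell}\ge|z|^{-\ell}$. The maximum principle gives $|\beta|\le t^N|z|^{-\ell}$, and (E1) gives the weighted $C^{2,1/2}$ bound. Thus $\mathcal L^{-1}$ is moderate.

\emph{Step 4: existence.} By (E3), $\F$ has a unique zero in a ball of radius $t^{-N'}$. It is negligible, as are its $s$-derivatives.

The equation $\F_4=0$ gives $i*db=Q^{\dg}$. Then $\F_2=0$ says that $F^\perp_{a_0}=0$, so $y_0=(a_0,\bar\Phi)$ is decoupled. It follows that $\rho^*a_0$ is flat and $i*F_{a_p}=Q^{\dg}$. Together with $\F_3=0$ and Lemma \ref{lem:eq}, this shows that $e^\beta\cdot(a_p,\bar\Phi)$ is a solution on $|z|\ge3$. On $3<|z|<4$ it agrees with $x'$, which is a solution on $\Delta_p(4)$ because $\F_1=0$.

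These two pieces form a solution $y_p$ on $\C$, with $b_p=b$ and $y_p^\infty=(\rho^*a_0,\bar\Phi)$. Taking $\iota_p$ to be the identity, we obtain a gluing datum $y$ with $G(y)=x'$. Hence $\Psi_t(y)=[x]$, and estimates (1) and (2) hold.

We check that the family is smooth. The section $Q^{\dg}=i*F_{a_p}$ is gauge invariant. Elliptic regularity for $y_p$ in local Coulomb gauges shows that it is jointly smooth in $(s,z)$, with every derivative bounded. It decays exponentially by Lemma \ref{lem:decay}(b), so by interpolation its derivatives do too. Thus $b$ is smooth, and all its derivatives decay rapidly. With $b$ given, $\F_1=\F_2=\F_3=0$ is an elliptic system for $U$, so $U$ is smooth. The same interpolation gives the decay of the derivatives of $\beta$. Frames of $y_0$ pull back by $\rho$ to frames of $y_p^\infty$, and in these frames the family is smooth.

\emph{Step 5: uniqueness.} Let $y$ be any gluing datum with $\Psi_t(y)=[x]$. The pair $G(y)$ is negligibly close to a solution in its complex gauge orbit, and that solution is unitarily equivalent to $x$. So, after a unitary gauge transformation,
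\[
G(y)=e^{\hat\gamma-\kappa u}\cdot e^{\kappa u}\cdot\bar x,
\]
where $\hat\gamma$ is negligible and Hermitian and $u$ is its diagonal part. Here we use that a complex gauge transformation near the identity is a unitary one times a product of this form.

The uniqueness of \eqref{eq:fermi} on $\Sigma_3$ gives $\Phi_0=\bar\Phi$, $\hat\gamma^{\off}=\chi\beta_p$ and $a^u=a_0+\chi b_p$. Extend $\iota_p$ by parallel transport to an isomorphism of $y_p^\infty$ with $(\rho^*a_0,\bar\Phi)$ on $|z|\ge3$. Then $(\hat\gamma,u,\beta_p,b_p)$ defines a zero of $\F$. By Lemma \ref{lem:decay}(b), $\beta_p$ and $b_p$ are negligible in the weighted norms. So this zero is the one found in Step 4, and $y$ is isomorphic to the datum constructed there.
\end{proof}

Thus $\Psi_t$ is a bijection with smooth inverse, which proves Theorem \ref{thm:main}(i).

\section{Comparison of the K\"ahler forms}
We now prove Theorem \ref{thm:main}(ii). By Corollary \ref{cor:charts}(b), it suffices to show that the difference of the forms is negligible, with all $s$-derivatives, in each chart. We use the family and the gauge of Proposition \ref{prop:inverse}.

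Choose frames of $y_0$ that are independent of $s$ at one point of each annulus. In the present gauge, the section $\sigma_v$ of \eqref{eq:sigma} becomes a diagonal section with
\[
\partial_v\nabla_{y_p^\infty}-d\sigma_v=\partial_v\mathfrak m\,\h\,d\theta\qquad\text{on }|z|\ge3.
\]
The frames are obtained by integrating $a_0$ and pulling back by $\rho$. Hence $\partial_v\mathfrak m$ is moderate, and $|\sigma_v|+|d\sigma_v|\le t^N|z|^{1+m/2}$ for coordinate vectors $v$. Both bounds hold with all $s$-derivatives.

Extend $\sigma_v$ from the annuli $3<|z|<6$ to all of $\Sigma$ by cut-off functions, keeping it diagonal on $\Sigma_3$. Use this one section to define $\eta^0_v$ on $\Sigma_3$ and, on the disks, the forms $\eta^p_v$ of $y_p$. Also put $\eta_v^\Sigma=\partial_v\nabla_x-\nabla_x\sigma_v$. By \eqref{eq:twistor},
\[
\varpi(v,v')=\int_\Sigma\tr(\eta^\Sigma_v\wedge\eta^\Sigma_{v'}).
\]
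Write $\langle\eta\rangle=\tr(\eta_v\wedge\eta_{v'})$. Since $\langle\eta^0\rangle$ vanishes on the annuli,
\[
\Big(\varpi-\varpi^{\ab}-\sum_p\varpi_{m_p}\Big)(v,v')
=\int_{\Sigma_4}\big(\langle\eta^\Sigma\rangle-\langle\eta^0\rangle\big)
+\sum_p\int_{\Delta_p(4)}\big(\langle\eta^\Sigma\rangle-\langle\eta^p\rangle\big)
-\sum_p\int_{|z|>4}\langle\eta^p\rangle.
\]
The first two terms are negligible by Proposition \ref{prop:inverse}(1), because all the factors are moderate. For the last term, Proposition \ref{prop:inverse}(2) gives
\[
\eta_v^p=\partial_v\mathfrak m\,\h\,d\theta+O\big(e^{-ct}|z|^{1+m/2-\ell}\big).
\]
The two leading terms have zero wedge product. The other terms are integrable against $r^{m+1}dr\,d\theta$, since $|d\theta|=r^{-1-m/2}$ and $\ell=3(m+2)$. Their integral is negligible. The same bounds hold for every $s$-derivative. This completes the proof of Theorem \ref{thm:main}. \qed

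\section{The limit at zeros of odd order}
In this section all zeros of $q_0$ have odd order, and we prove Theorem \ref{thm:odd}.

\subsection{The local moduli spaces}
A decoupled solution on $\Sigma_3$ is $(a_0,t\sqrt q\,\h)$, where $a_0$ preserves $\h$ and $F^\perp_{a_0}=0$. The set $\mathcal T$ of their isomorphism classes is independent of $q$. Two of them differ by a flat unitary line bundle on the double cover with trivial norm. Such a bundle has trivial boundary holonomy, so $\mathcal T$ is a torsor over $\Prym(\widetilde S/\Sigma)$.

Each $\iota_p$ exists and is unique up to sign, and the sign is absorbed by the automorphism $-1$ of $y_p$. Therefore
\begin{equation}\label{eq:product}
\Y_t=\mathcal T\times\Big\{(q,(w_p))\in B\times\prod_p\W_{m_p}\ :\ P(w_p)=\widetilde P_p(t,q)\Big\}.
\end{equation}
For $m=2k+1$, split the coefficients of $P$ into $c'=(c_0,\dots,c_{k-1})$ and $c''=(c_k,\dots,c_{m-2})$.

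\begin{proposition}\label{prop:manifold}
For odd $m$, the set $\W_m$ is a manifold whose smooth maps are the smooth families. The map $P:\W_m\to\mathcal P_m$ is proper, and $c''$ is a submersion. The space $\W_1$ is a point.
\end{proposition}
\begin{proof}
Apply Theorem \ref{thm:main} to an auxiliary curve of large genus, with $d=0$. By Bertini's theorem it has a differential with one zero $p$ of order $m$ and all other zeros simple. By \eqref{eq:HM} and Riemann--Roch, $q\mapsto P_p(q)$ is a submersion there. So we may take $B\cong B_1\times B_2$, with $B_1$ a neighborhood of $z^m$ in $\mathcal P_m$. Let $B_{1,t}$ be the rescaling of $B_1$ by \eqref{eq:scale}; these sets exhaust $\mathcal P_m$. Then \eqref{eq:product} becomes
\[
\HH^{-1}(t^2B)\cong\mathcal T\times B_2\times\W_1^{\,|Z|-1}\times P^{-1}(B_{1,t}),
\]
compatibly with smooth families. Freezing the first three factors is a smooth idempotent map of the left side. Its image is a closed submanifold \cite[Theorem 1.13]{KMS}. This gives the manifold structure, and properness follows from that of $\HH$.

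The image of $d\HH$ is $H^0(K^2(-V))$, where $V$ is the divisor of zeros of the Higgs field \cite[Proposition 2.7]{HHL}; see also \cite{Hi19}. Here $V$ is the divisor of a polynomial $v(z)$ in $\Delta_p(1)$ with $v^2\mid P$. Thus $\deg v\le k$ and $v\mid P'$. By \eqref{eq:HM}, $\dot q$ vanishes on $V$ exactly when $v\mid\dot P$. So the image of $dP$ consists of the multiples of $v$ of degree at most $m-2$. Their coefficients in degrees $\ge k$ are arbitrary, so $c''$ is a submersion.

For $m=1$, a regular Hitchin fiber is $\mathcal T\times\W_1^{\,|Z|}$. It is connected and has the dimension of $\mathcal T$, so $\W_1$ is a point.
\end{proof}

It follows that $\M_m=\{c''=0\}$ is a manifold. For $v$ tangent to $\M_m$ we have $\partial_v\lambda=O(|z|^{-3/2})\,dz$ and $\sigma_v=O(|z|^{-1/2})$. By Stokes' theorem, $\varpi_m$ restricts to the convergent integral $\int_\C\tr(\partial_v\nabla_y\wedge\partial_{v'}\nabla_y)$.

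\subsection{The embeddings}
Let $\mathsf D=\sum_p\frac{m_p-1}2\,p$, so that $\deg\mathsf D<2g-2$. By \eqref{eq:HM} and Riemann--Roch, the map $q\mapsto(c'(P_p(q)))_p$ is a submersion at $q_0$. The kernel of its differential is $H^0(K^2(-\mathsf D))$. We identify this kernel with $H^0(\widetilde S,K_{\widetilde S})^-$ by $\dot q\mapsto\dot q/2\sqrt{q_0}$. If $\pi$ is a linear projection of $\mathcal B$ onto it, then $c'$ and $\pi(q-q_0)$ are coordinates on $B$.

Near a relatively compact part of $\M_{m_p}$, trivialize the submersion $c''$ by a map $\phi_p(w,c'')$ with $\phi_p(w,0)=w$. Given $(\dot q,[a_0],(w_p))\in U$, we look for $q$ with
\begin{equation}\label{eq:solveq}
\pi(q-q_0)=\dot q/t,\qquad\tilde c'_p=c'\big(\phi_p(w_p,\tilde c''_p)\big),
\end{equation}
where $(\tilde c'_p,\tilde c''_p)$ are the coefficients of $\widetilde P_p(t,q)$.

The exponent in \eqref{eq:scale} is at least $1+\frac1{m+2}$ for $j<k$, and at most $1-\frac1{m+2}$ for $j\ge k$. Regard $\dot q$ and $\tilde c'$ as bounded independent variables that determine $q$. Then
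\begin{equation}\label{eq:small}
t(q-q_0)=\dot q+O(t^{-\delta}),\qquad\tilde c''=O(t^{-\delta}),
\end{equation}
with all derivatives. So the second equation in \eqref{eq:solveq} is a contraction in $\tilde c'$, and it has a unique bounded solution. Define
\[
\Theta_t(\dot q,[a_0],(w_p))=\Psi_t\big([a_0],\,q,\,(\phi_p(w_p,\tilde c_p''))\big).
\]
By \eqref{eq:product} this is an open embedding, since $\dot q$, $[a_0]$ and $w_p$ can be recovered smoothly from the image. If $\dot q=0$ and all $c'(w_p)=0$, then $q=q_0$. So the central fiber is mapped onto $\HH^{-1}(t^2q_0)$.

The gluing data in this formula form a moderate family. By Corollary \ref{cor:charts}, $\Theta_t$ is moderate, so the error in Theorem \ref{thm:main}(ii) pulls back to a negligible form. By \eqref{eq:small}, the pull-back of $\varpi_{m_p}$ is $\varpi_{m_p}|_{\M_{m_p}}+O(t^{-\delta})$.

The forms $\hat\eta_v$ vanish near the boundary. Hence $\varpi^{\ab}$ is the cup product on $H^1(\widetilde S,\C)^-$, applied to the derivatives of the class $\zeta^{-1}[t\sqrt q]+[a_0]+\zeta[t\overline{\sqrt q}]$. The class $[\sqrt q]$ is holomorphic in $q$, so \eqref{eq:small} gives
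\[
[t\sqrt q]=[t\sqrt{q_0}]+[\dot q/2\sqrt{q_0}]+O(t^{-\delta}).
\]
Thus $\varpi^{\ab}$ converges to the twistor form $\varpi^{\mathrm{flat}}$ of the flat $L^2$-metric on the first two factors of $\M_\infty$. Altogether, in every $C^l(U)$,
\begin{equation}\label{eq:limit}
\Theta_t^*\varpi=\varpi^{\mathrm{flat}}+\sum_p\varpi_{m_p}|_{\M_{m_p}}+O(t^{-\delta}).
\end{equation}

\subsection{Nondegeneracy of the limit}
We claim that $g_t=\Theta_t^*g_{L^2}$ is uniformly bounded below on compact sets. Suppose that tangent vectors $v_t$ converge to $v$ and that $|v_t|_{g_t}\to0$. We must show that $v=0$.

A vector tangent to $\mathcal T$ is represented by a fixed closed diagonal form supported in $\Sigma_6$, so its $g_t$-length is bounded. Pairing $v_t$ with these vectors in \eqref{eq:limit}, for all $\zeta$, shows that the flat component of $v$ vanishes.

Next, $|v_t|_{g_t}\to0$ means that the derivative of the solution $x$ along $v_t$ is $D_x\gamma_t+o(1)$ in $L^2$, with $\gamma_t$ skew-Hermitian. Restrict to a fixed large disk $|\tilde z|<R$ at $p$. There $x$ and its derivative converge to $y_p$ and $\partial_vy_p$. The pull-back by $f_q$ contributes only a Lie derivative along a vector field of size $O(t^{2/(m+2)-1})$, which tends to zero.

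Since $P$ has odd degree, $y_p$ is irreducible on this disk. So $\|\gamma\|_{W^{1,2}}\le C\|D_{y_p}\gamma\|_{L^2}$ there, and the $\gamma_t$ converge. Letting $R\to\infty$, we get $\partial_vy_p=D_{y_p}\gamma$ on $\C$. After a change of gauge, $\partial_vy_p=0$. The glued family in the proof of Proposition \ref{prop:manifold} then has zero derivative. As that family defines the manifold structure, the component of $v$ in $\M_{m_p}$ vanishes. This proves the claim.

The top power of each K\"ahler form is a constant multiple of the volume form of $g_t$. By the claim, the three limiting forms in \eqref{eq:limit} are nondegenerate. The metric and the complex structures are rational expressions in these forms. So they converge at the rate $t^{-\delta}$ to a hyperk\"ahler structure, which is a product because the forms are. Every odd $m$ occurs on the auxiliary curve of Proposition \ref{prop:manifold}, so every $\M_m$ is hyperk\"ahler. This proves Theorem \ref{thm:odd}. \qed

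\section{The growth of curvature}
We conclude by proving Theorem \ref{thm:curv}.

\subsection{The upper bound}\label{ssec:upper}
Let $x$ be a solution of rank $n$, and put $t=2+\|\Phi\|_{L^2}$. By compactness we may assume that $t$ is large. The Weitzenb\"ock formula gives $d^*d|\Phi|\le C|\Phi|$, so $|\Phi|\le Ct$ and $|F_A|\le Ct^2$. Elliptic estimates on balls of radius $1/t$ give $|v|\le Ct$ for harmonic tangent vectors $v$ of unit $L^2$-norm.

The moduli space is a hyperk\"ahler quotient of a flat space. We use the Gauss and O'Neill formulas, as in \cite{Bi,Sw}. They bound each sectional curvature by a sum of terms $\langle L_x^{-1}f,f\rangle$, where $f$ is a pointwise bilinear expression in two unit harmonic vectors. Thus $\|f\|_{L^1}\le C$ and $|f|\le Ct^2$. By \eqref{eq:log}, Kato's inequality and Lemma \ref{lem:gap},
\[
|\langle f,\gamma\rangle|\le\int|f|\,|\gamma|\le C\|\gamma\|_{L^2}+C\sqrt{\log t}\,\big\|d|\gamma|\big\|_{L^2}\le C\sqrt{\log t}\,\|D_x\gamma\|_{L^2}.
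\]
Taking $\gamma=L_x^{-1}f$ gives $\langle L_x^{-1}f,f\rangle\le C\log t$. This proves Theorem \ref{thm:curv}(i).

\subsection{The lower bound}
If all zeros of $q_0$ have odd order, the curvature on the fiber is bounded by Theorem \ref{thm:odd}. Suppose now that $p$ is a zero of even order $m$.

The circle acts on $\Y_t$ by $\iota_p\mapsto\iota_pe^{ic\h}$, $c\in\mathbb R/2\pi\mathbb Z$. This rotates the frame of $y_p$ by a constant, so it preserves $\varpi^{\ab}+\sum\varpi_{m_p}$. Let $\mathcal K$ be the generator of the corresponding action on $\HH^{-1}(t^2B)$.

On Higgs bundles, the action changes the clutching map over an annulus around $p$ by the holomorphic automorphism $e^{ic\Phi/\lambda}$, where $\lambda^2=q(x)$. So, up to sign, $\mathcal K$ is the Dolbeault class of
\begin{equation}\label{eq:K}
(i\,\bar\partial\psi\;\Phi/\lambda,\ 0).
\end{equation}
Here $\psi$ is any function on $\Delta_p(6)$ that vanishes on a disk containing the roots and equals $1$ near the boundary. Taking a fixed $\psi$ shows that $\mathcal K$ is moderate. By Theorem \ref{thm:main}(ii), the Lie derivative of $g_{L^2}$ along $\mathcal K$ is therefore negligible.

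\emph{A fixed point.} Since $q_0$ is not a square, its double cover over $\Sigma_3$ is connected. By Poincar\'e duality, closed odd $1$-forms on the cover have arbitrary periods around the zeros of even order. So, starting from any gluing datum over $q_0$, we can change $y_0$ to have $\alpha=0$ at $p$, keeping the other boundary holonomies. Then we can take $y_p=(d,\,tz^{m/2}\h\,dz)$. As $e^{ic\h}$ is an automorphism of this $y_p$, we obtain a fixed point $x_*\in\HH^{-1}(t^2q_0)$.

Points with smooth spectral curve are dense. At such a point $y_0$ and $y_p$ have only the automorphisms $\pm1$, so the stabilizer is finite. Hence the linear circle action at $x_*$ is nontrivial. Its weights are integers, so $|\nabla_e\mathcal K|\ge1$ for some unit vector $e$ at $x_*$.

\emph{The orbits are short.} We have $\|\tr(\Phi\dot\Phi)\|_{L^2}\le Ct\|\dot\Phi\|_{L^2}$. So $|q-q_0|\le C/t$ on the unit ball around $x_*$, and there the roots of $P_p(q)$ satisfy $|z|\le Ct^{-1/m}$. The annulus $t^{-1/(2m)}\le|z|\le1$ has $|t^2q|$-distance at least $c\sqrt t$ from the zeros. On it $|\Phi/\lambda|\le C$ by Lemma \ref{lem:decay}. In \eqref{eq:K}, take $\psi$ linear in $\log|z|$ on this annulus. Then $\|d\psi\|^2_{L^2}\le C/\log t$, and so
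\[
|\mathcal K|\le\epsilon:=C(\log t)^{-1/2}\qquad\text{on the unit ball around }x_*.
\]

Let $\Lambda$ be the supremum of $|\Rm|$ on the ball of radius $2\epsilon$ around $x_*$. Along the geodesic with initial vector $e$, the field $\mathcal K$ satisfies the Jacobi equation up to a negligible error. Therefore $|\mathcal K''|\le C\Lambda\epsilon+O(e^{-ct})$. Taylor's formula at distance $2\epsilon$ gives
\[
\epsilon\ge2\epsilon-2\epsilon^2\big(C\Lambda\epsilon+O(e^{-ct})\big).
\]
Hence $\Lambda\ge c\,\epsilon^{-2}\ge c'\log t$. This proves Theorem \ref{thm:curv}(ii). \qed

\begin{thebibliography}{99}
\bibitem{Bi} R. Bielawski, \emph{Curvature of hyperk\"ahler quotients}, arXiv:math/0702889.
\bibitem{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).
\bibitem{BG} H. Brezis and T. Gallouet, \emph{Nonlinear Schr\"odinger evolution equations}, Nonlinear Anal. 4 (1980).
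\bibitem{Ca} S. Cao, \emph{Asymptotics of Hitchin metrics and modularity of exceptional ALG gravitational instantons}, arXiv:2611.25655.
\bibitem{CL} G. Chen and N. Li, \emph{Asymptotic geometry of the moduli space of rank two irregular Higgs bundles over the projective line}, arXiv:2206.11883.
\bibitem{DN} D. Dumas and A. Neitzke, \emph{Asymptotics of Hitchin's metric on the Hitchin section}, Comm. Math. Phys. 367 (2019).
\bibitem{Fr} L. Fredrickson, \emph{Exponential decay for the asymptotic geometry of the Hitchin metric}, Comm. Math. Phys. 375 (2020).
\bibitem{FN} L. Fredrickson and A. Neitzke, \emph{From $S^1$-fixed points to $\mathcal W$-algebra representations}, arXiv:1709.06142.
\bibitem{FZ} L. Fredrickson and M. Zimet, \emph{Hyper-K\"ahler manifolds from Riemann--Hilbert problems I: Ooguri--Vafa-like model geometries}, preprint (2025).
\bibitem{GMN1} D. Gaiotto, G. Moore and A. Neitzke, \emph{Four-dimensional wall-crossing via three-dimensional field theory}, Comm. Math. Phys. 299 (2010).
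\bibitem{GMN2} D. Gaiotto, G. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. 234 (2013).
\bibitem{HHL} S. He, J. Horn and N. Li, \emph{The asymptotics of the $\mathrm{SL}_2(\C)$-Hitchin metric on the singular locus: subintegrable systems}, arXiv:2506.04957.
\bibitem{Hi87} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{Hi19} N. Hitchin, \emph{Critical loci for Higgs bundles}, Comm. Math. Phys. 366 (2019).
\bibitem{Hi21} N. Hitchin, \emph{Integrable systems and special K\"ahler metrics}, EMS Surv. Math. Sci. 8 (2021).
\bibitem{HWX} Z. Huang, S. Wang and B. Xu, \emph{Local models for special K\"ahler metric singularities along the discriminant locus of the $\mathrm{SL}_2(\C)$ Hitchin base}, arXiv:2601.03761.
\bibitem{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).
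\bibitem{KMS} I. Kol\'a\v r, P. Michor and J. Slov\'ak, \emph{Natural operations in differential geometry}, Springer, 1993.
\bibitem{MSWW16} R. Mazzeo, J. Swoboda, H. Weiss and F. Witt, \emph{Ends of the moduli space of Higgs bundles}, Duke Math. J. 165 (2016).
\bibitem{MSWW19} R. Mazzeo, J. Swoboda, H. Weiss and F. Witt, \emph{Asymptotic geometry of the Hitchin metric}, Comm. Math. Phys. 367 (2019).
\bibitem{Mo16} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).
\bibitem{Mo23} T. Mochizuki, \emph{Asymptotic behaviour of the Hitchin metric on the moduli space of Higgs bundles}, arXiv:2305.17638.
\bibitem{MS} T. Mochizuki and Sz. Szab\'o, \emph{Asymptotic behaviour of large-scale solutions of Hitchin's equations in higher rank}, arXiv:2303.04913.
\bibitem{Na} D. Nackan, \emph{Interpreting the Ooguri--Vafa symplectic form \`a la Atiyah--Bott}, arXiv:2409.19789.
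\bibitem{Si} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem{Sw} J. Swoboda, \emph{Sectional curvature asymptotics of the Higgs bundle moduli space}, arXiv:1701.03293.
\bibitem{Tu} I. Tulli, \emph{The Ooguri--Vafa space as a moduli space of framed wild harmonic bundles}, arXiv:1912.00261.
\end{thebibliography}
\end{document}
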